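\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\reals{{\mathbb R}}
\def\complex{{\mathbb C}}
\def\expect{{\mathbb E}}
\def\one{{\mathbf 1}}
\def\bA{{\mathbf A}}
\def\bC{{\mathbf C}}
\def\cN{{\mathcal N}}
\def\cH{{\mathcal H}}
\def\cE{{\mathcal E}}
\def\frakG{{\mathfrak G}}
\def\eps{\varepsilon}
\def\dist{\operatorname{dist}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\newcommand{\norm}[1]{\|#1\|}

\begin{document}
\setcounter{tocdepth}{1}

\title{A Nonlinear Babenko--Beckner Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

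The nonlinear Fourier transform, or Dirac scattering transform, of an integrable function
$f:\reals\to\complex$ is defined through the system
\begin{equation}\label{eq:dirac}
\partial_x a=\overline{f(x)}\,e^{2\pi ix\xi}\,b,\qquad
\partial_x b=f(x)\,e^{-2\pi ix\xi}\,a,\qquad (a,b)(-\infty,\xi)=(1,0).
\end{equation}
Solutions satisfy $|a|^2-|b|^2=1$ for real $\xi$, and the size of the transform is measured by
\begin{equation}
\cN f(\xi)=\big(\log|a(+\infty,\xi)|^2\big)^{1/2}.
\end{equation}
To first order in $f$ this equals $|\widehat f(\xi)|$, where
$\widehat f(\xi)=\int e^{-2\pi ix\xi}f(x)\,dx$.

Let $p\in(1,2)$ and $q=p/(p-1)$. By work of Christ and Kiselev \cite{CK1}, \cite{CK2},
the limit $\cN f=\lim_{R\to\infty}\cN(f\one_{[-R,R]})$ exists almost everywhere for each $f\in L^p$,
and obeys the nonlinear Hausdorff--Young inequality
\begin{equation}\label{eq:NHY}
\norm{\cN f}_q\le \bC_p\norm{f}_p .
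\end{equation}
We write $\bC_p$ for the least admissible constant.
For the linear transform the least constant is
\begin{equation}
\bA_p=p^{1/2p}q^{-1/2q},
\end{equation}
as was shown by Babenko \cite{babenko} for even integers $q$ and by Beckner \cite{beckner} for all $q$.
Small Gaussians show that $\bC_p\ge\bA_p$.

Muscalu, Tao and Thiele \cite{MTT} asked whether $\bC_p$ stays bounded as $p\to2$.
Kova\v{c} \cite{kovac} proved this in a Cantor group model, and Suragan \cite{suragan}
recently answered the question by proving that $\bC_p\le1$.
Kova\v{c}, Oliveira e Silva and Rup\v{c}i\'c \cite{KOR} had put forward the stronger conjecture that
$\bC_p=\bA_p$, and had verified the corresponding inequality for certain classes of small functions.
As far as we know, the value of $\bC_p$ has not been found for any $p\in(1,2)$,
nor has it been shown to be less than $1$.

We prove the conjecture for all of Babenko's exponents, for all exponents close to them,
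and for all large real $q$.

\begin{theorem}\label{thm:main}
There is an open set $\cE\subset(2,\infty)$, containing every even integer $q\ge4$ and
a half-line $[q_0,\infty)$, such that $\bC_p=\bA_p$ whenever $q=p/(p-1)\in\cE$.
For these exponents, every nonzero $f\in L^p(\reals)$ satisfies the strict inequality
\begin{equation}
\norm{\cN f}_q<\bA_p\norm{f}_p .
\end{equation}
\end{theorem}

We do not settle the conjecture for the bounded set of exponents outside $\cE$.
For these we determine the constant to within $0.6$ percent.

\begin{corollary}\label{cor:allp}
For every $p\in(1,2)$ one has $\bC_p<1$ and $\bA_p\le\bC_p\le 1.006\,\bA_p$.
\end{corollary}

\subsection{Refinements}
Let $\frakG$ be the set of Gaussians $ce^{-\alpha x^2+vx}$, with $\alpha>0$ and $c,v\in\complex$,
and let $\dist_p(f,\frakG)=\inf_{G\in\frakG}\norm{f-G}_p$.
Lieb \cite{lieb} proved that Gaussians are the only extremizers of the linear inequality.
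Christ \cite{christ} proved that for each $p\in(1,2)$ there is $c>0$ such that
\begin{equation}\label{eq:christ}
\norm{\widehat f}_q\le\Big[\bA_p-c\Big(\frac{\dist_p(f,\frakG)}{\norm f_p}\Big)^2\Big]\norm f_p
\qquad\text{for all } 0\ne f\in L^p .
\end{equation}

The nonlinear analogue of \eqref{eq:christ} contains a second remainder term, which measures the
strength of the nonlinearity. The $L^1$ norm has the right scaling for this purpose,
but it may be infinite, and we use a relaxed form of it.

\begin{definition}
The amplitude of a nonzero function $f\in L^p$ is
\[
\sigma_p(f)=\inf_{g\in L^1\cap L^p}\Big(\norm g_1+\frac{\norm{f-g}_p}{\norm f_p}\Big).
\]
\end{definition}

One has $0<\sigma_p(f)\le\min(1,\norm f_1)$, and $\sigma_p$ is continuous on $L^p\setminus\{0\}$.

\begin{theorem}\label{thm:sharpened}
Let $q\in\cE$. There is $c>0$ such that for every nonzero $f\in L^p(\reals)$,
\begin{equation}\label{eq:sharpened}
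\norm{\cN f}_q\le\Big[\bA_p-c\Big(\frac{\dist_p(f,\frakG)}{\norm f_p}\Big)^2-c\,\sigma_p(f)^2\Big]\norm f_p .
\end{equation}
\end{theorem}

Neither exponent $2$ can be lowered. In particular, a function that nearly attains the constant
must be close to a Gaussian, and must have small amplitude.
For small amplitudes no restriction on the exponent is needed.

\begin{theorem}\label{thm:small}
For every $p\in(1,2)$ there are $c,\sigma_0>0$ such that \eqref{eq:sharpened} holds
whenever $\sigma_p(f)\le\sigma_0$, and in particular whenever $\norm f_1\le\sigma_0$.
\end{theorem}

In \cite{KOR} the permitted size of $\norm f_1$ depends on two further parameters, which restrict the shape of $f$.

\subsection{Causal kernels}
The central step is a linear theorem. It shows that Babenko's inequality does not depend on
translation invariance. One-sided analyticity is enough.

\begin{definition}
Let $\cH$ be a separable complex Hilbert space. A continuous map $v:\reals^2\to\cH$ with $|v|\le1$
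is a causal kernel if, whenever $x<y$,
\begin{equation}\label{eq:causal}
\langle v(y,\xi),v(x,\xi)\rangle=e^{2\pi i(y-x)\xi}S_{x,y}(\xi),
\end{equation}
where $S_{x,y}$ extends to a bounded continuous function on $\{\Im\xi\ge0\}$ that is holomorphic in the interior.
The associated causal operator is $Th(\xi)=\int h(x)v(x,\xi)\,dx$.
\end{definition}

\begin{theorem}\label{thm:causal}
Let $q\ge 4$ be an even integer. Every causal operator satisfies
\[
\norm{Th}_{L^q(\reals;\cH)}\le\bA_p\norm h_p .
\]
\end{theorem}

Babenko's theorem is the case $v=e^{2\pi ix\xi}$. The link with \eqref{eq:NHY} is that
$\cN f=|T_f\bar f|$ for a causal operator $T_f$ depending on $f$.

Several ideas in the proof come from earlier work.
The representation of $\cN f$ as a Hilbert space norm is a continuous version of the
one found by Suragan \cite{suragan} for the discrete transform. He derived from it an orthogonality relation,
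and then interpolated. Our starting point is that causality, unlike orthogonality, survives
when tensor powers are restricted to increasing curves. The curves are chosen by monotone transport,
which we combine with the arithmetic-geometric mean inequality as in Barthe's proof \cite{barthe}
of the sharp Young inequality. The quartic term in the expansion of $(\cN f)^2$, its sign at Gaussians,
and its use together with \eqref{eq:christ} are due to \cite{KOR}.
Variation norms were applied to the nonlinear Fourier transform in \cite{OSTTW}.

\section{Outline of the proof}

\begin{enumerate}
\item Causal operators are contractions on $L^2$, by Poisson's formula, and $\cN f=|T_f\bar f|$.

\item For $q=2n$ we write $(Th)^{\otimes n}$ as an integral over $\reals^n$, and foliate $\reals^n$ by
increasing curves adapted to $|h|$. Each curve carries a causal kernel.
The $L^2$ bound on each curve gives Theorem~\ref{thm:causal}.

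\item Near equality in this argument forces all the vectors $T(h\one_{(-\infty,x)})(\xi)$
to be nearly parallel to $Th(\xi)$.

\item For the nonlinear transform these vectors lie on a curved surface in $\ell^2$.
So for $q$ near an even integer, near-extremizers have small amplitude.
By \eqref{eq:christ} they are then close to Gaussians.

\item At small amplitude, $(\cN f)^2=|\widehat f|^2-Qf+\cdots$, and near Gaussians
the quartic term $Qf$ lowers the $L^q$ norm.
The expansion can fail at some frequencies because of low, wide tails of $f$.
A stopping time argument shows that such tails lose more than they gain.

\item For large $q$ we argue directly. The $L^q$ norm is then carried by frequencies at which
the main part of $f$ exhibits almost no cancellation, and at those frequencies $Qf$ is positive.
\end{enumerate}

\section{Notations}

The exponents $p,q$ are always conjugate, as are $p_j,q_j$. We often use the identities
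\[
q/p=q-1,\qquad (p-1)(q-1)=1,\qquad \bA_p^q=p^{(q-1)/2}q^{-1/2},
\]
and the bounds $2\le p^{q-1}\le e$.
Inner products are linear in the first variable. For vectors $X,Y$ in a Hilbert space,
\[
|X\wedge Y|=\big(|X|^2|Y|^2-|\langle X,Y\rangle|^2\big)^{1/2}=|X|\dist(Y,\complex X).
\]
This is a seminorm in each argument, and is at most $|X||Y|$.

It suffices to prove \eqref{eq:NHY} and \eqref{eq:sharpened} for $f\in L^1\cap L^p$, by Fatou's lemma and
the continuity of their right-hand sides. All functions to which $\cN$ is applied below are integrable.
We write
\begin{equation}\label{eq:normalize}
f=\kappa\phi,\qquad \kappa=\norm f_p,\qquad u=\kappa^{-1}\cN f,\qquad
W=\kappa^{-2}\big(|\widehat\phi|^2-u^2\big).
\end{equation}
Thus $\norm u_q$ is the ratio to be estimated.

By symmetries we mean translations, modulations, multiplication by unimodular constants, and the
dilations $f\mapsto\lambda f(\lambda\,\cdot)$. They preserve $\norm u_q$, $\sigma_p(f)$ and
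$\dist_p(\phi,\frakG)$. A dilation replaces $\phi$ by $\lambda^{1/p}\phi(\lambda\,\cdot)$
and $\kappa$ by $\lambda^{1/q}\kappa$. The letter $G$ denotes from now on the Gaussian
$G(x)=p^{1/2p}e^{-\pi x^2}$. It satisfies $\norm G_p=1$ and $\norm G_1<\tfrac32$.

A sequence $h_j\in L^{p_j}$ is said to be tight at heights $\lambda_j>0$ if
\[
\lim_{K\to\infty}\ \limsup_{j\to\infty}\int_{|\log(|h_j|/\lambda_j)|>K}|h_j|^{p_j}=0 .
\]
This property passes from $(h_j)$ to $(\tilde h_j)$ if $\norm{h_j-\tilde h_j}_{p_j}\to0$,
because $|\tilde h_j|\le2|h_j-\tilde h_j|$ wherever $|h_j|$ and $|\tilde h_j|$ differ by more than a factor of $2$.

\section{Generalities}

\begin{lemma}[Bessel inequality]\label{lemma:bessel}
Every causal operator satisfies $\norm{Th}_q\le\norm h_p$ for $1\le p\le2$.
\end{lemma}

\begin{proof}
The case $p=1$ is clear, and by the Riesz--Thorin theorem it suffices to treat $p=2$.
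Let $h\in L^1\cap L^2$. By \eqref{eq:causal} and Poisson's formula at the point $iR$,
\[
\int|Th(\xi)|^2\frac{R^2\,d\xi}{R^2+\xi^2}
=2\pi R\,\Re\iint_{x<y}h(y)\overline{h(x)}\,e^{-2\pi R(y-x)}S_{x,y}(iR)\,dx\,dy .
\]
Since $|S_{x,y}|\le1$ on $\reals$, also $|S_{x,y}(iR)|\le1$. The right-hand side is therefore at most
\[
\iint_{\reals^2}|h(x)h(y)|\,\pi Re^{-2\pi R|x-y|}\,dx\,dy\le\norm h_2^2 .
\]
Let $R\to\infty$.
\end{proof}

As in \cite{suragan}, embed the unit disc in $\ell^2$ by
\[
\iota(\rho)=\big(\rho^k/\sqrt k\big)_{k\ge1},\qquad
\langle\iota(\rho),\iota(\rho')\rangle=-\log(1-\rho\overline{\rho'}).
\]

\begin{lemma}[Linearization]\label{lemma:linearization}
Let $f\in L^1$, let $(a,b)$ solve \eqref{eq:dirac}, and let $\rho=\bar b/a$.
There is a causal operator $T_f$, with $\cH=\ell^2$, such that
\begin{equation}\label{eq:partial}
T_f\big(\bar f\,\one_{(-\infty,x)}\big)(\xi)=\iota(\rho(x,\xi))\qquad\text{for }-\infty\le x\le\infty .
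\end{equation}
In particular $\cN f=|T_f\bar f|$.
\end{lemma}

\begin{proof}
From \eqref{eq:dirac} we get $\partial_x\rho=\bar fe^{2\pi ix\xi}a^{-2}$. Hence
$\partial_x\iota(\rho)=\bar f\,v$, where
\[
v(x,\xi)=e^{2\pi ix\xi}\,a(x,\xi)^{-2}\big(\sqrt k\,\rho(x,\xi)^{k-1}\big)_{k\ge1}.
\]
This gives \eqref{eq:partial}. Moreover $|\iota(\rho)|^2=-\log(1-|\rho|^2)=\log|a|^2$.

It remains to see that the continuous map $v$ is causal. Summing the series gives
\[
\langle v(y,\xi),v(x,\xi)\rangle=e^{2\pi i(y-x)\xi}a_{x,y}(\xi)^{-2},\qquad
a_{x,y}=a(y)\overline{a(x)}-\overline{b(y)}\,b(x).
\]
In particular $|v|=1$. The fundamental matrix of \eqref{eq:dirac} is
\begin{equation}\label{eq:matrix}
M=\begin{pmatrix}a&\bar b\\ b&\bar a\end{pmatrix},
\end{equation}
and $a_{x,y}$ is the upper left entry of $M(y)M(x)^{-1}$. So $a_{x,y}$ is the first component of the
solution $(a_{x,y},b_{x,y})$ of the system, in the variable $y$, that equals $(1,0)$ at $y=x$.
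This solution is entire in $\xi$. For complex $\xi$ put $\beta=e^{2\pi iy\xi}b_{x,y}$. Then
$\partial_ya_{x,y}=\bar f\beta$ and $\partial_y\beta=2\pi i\xi\beta+fa_{x,y}$, so
\[
\partial_y\big(|a_{x,y}|^2-|\beta|^2\big)=4\pi(\Im\xi)|\beta|^2 .
\]
Thus $|a_{x,y}(\xi)|\ge1$ when $y>x$ and $\Im\xi\ge0$, and $S_{x,y}=a_{x,y}^{-2}$ is as required.
\end{proof}

These two lemmas give Suragan's bound $\norm u_q\le1$. They also show that for any splitting
$\phi=g+h$ into integrable functions,
\begin{equation}\label{eq:split}
u\le\norm g_1+|T_f\bar h|,\qquad \norm{T_f\bar h}_q\le\norm h_p,\qquad\norm{T_f\bar h}_2\le\norm h_2 .
\end{equation}

\section{Even exponents}

In this section $q=2n$ with $n\ge2$ an integer.

\subsection{Proof of Theorem~\ref{thm:causal}}
By density we may assume that $\norm h_p=1$ and that $|h|$ is continuous, positive and integrable.
Let $\gamma(y)=e^{-\pi y^2}$. There is an increasing $C^1$ diffeomorphism $\Psi$ of $\reals$ such that
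\begin{equation}\label{eq:transport}
|h(\Psi(y))|^p\,\Psi'(y)=\gamma(y).
\end{equation}
Then $h(\Psi)\Psi'=\omega\gamma^{1/p}(\Psi')^{1/q}$ with $|\omega|=1$, and so
\begin{equation}\label{eq:w}
Th(\xi)=\int\gamma(y)^{1/p}w(y,\xi)\,dy,\qquad w(y,\xi)=\omega(y)\Psi'(y)^{1/q}v(\Psi(y),\xi).
\end{equation}

Write points of $\reals^n$ as $y_i=\tau_i+s/\sqrt n$, where $s\in\reals$ and $\tau$ lies in the hyperplane
$\sum_i\tau_i=0$. Let $\expect$ denote the average over this hyperplane with respect to the probability measure
$p^{-(n-1)/2}e^{-\pi|\tau|^2/p}\,d\tau$. By Fubini's theorem the integral
\[
c_\tau(\xi)=\int e^{-\pi s^2/p}\,w(y_1,\xi)\otimes\dots\otimes w(y_n,\xi)\,ds
\]
converges absolutely for almost every $\tau$, and
\begin{equation}\label{eq:tensor}
(Th)^{\otimes n}=p^{(n-1)/2}\,\expect\,c_\tau .
\end{equation}

Fix such a $\tau$. Each $x_i(s)=\Psi(\tau_i+s/\sqrt n)$ is an increasing diffeomorphism of $\reals$,
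and so is $X(s)=\sum_ix_i(s)$. Define a kernel with values in $\cH^{\otimes n}$ by
\[
v_\tau(X(s),\xi)=v(x_1(s),\xi)\otimes\dots\otimes v(x_n(s),\xi).
\]
If $s<s'$ then $x_i(s)<x_i(s')$ for every $i$, and therefore
\[
\langle v_\tau(X(s'),\xi),v_\tau(X(s),\xi)\rangle
=e^{2\pi i(X(s')-X(s))\xi}\prod_{i=1}^nS_{x_i(s),x_i(s')}(\xi).
\]
Thus $v_\tau$ is causal. Its operator maps the function $k$ defined by
\[
k(X(s))X'(s)=e^{-\pi s^2/p}\prod_i\omega(y_i)\Psi'(y_i)^{1/q}
\]
to $c_\tau$. Since $2/q=1/n$ and $X'(s)=n^{-1/2}\sum_i\Psi'(y_i)$, Lemma~\ref{lemma:bessel} gives
\[
\norm{c_\tau}_2^2\le\norm k_2^2=n^{-1/2}\int e^{-2\pi s^2/p}R(y)\,ds,
\qquad R(y)=\frac{\prod_i\Psi'(y_i)^{1/n}}{\frac1n\sum_i\Psi'(y_i)}\le1 .
\]

Let $\mu$ be the probability measure on $\reals^n$ with density proportional to
$e^{-\pi(|\tau|^2+2s^2)/p}$. Note that $p^{n-1}n^{-1/2}(p/2)^{1/2}=\bA_p^q$.
Averaging over $\tau$ and using \eqref{eq:tensor}, we obtain
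\begin{equation}\label{eq:refined}
\norm{Th}_q^q+p^{n-1}\,\expect\norm{c_\tau-\expect c_\tau}_2^2
=p^{n-1}\,\expect\norm{c_\tau}_2^2\le\bA_p^q\int R\,d\mu\le\bA_p^q .
\end{equation}
This proves the theorem. \qed

\medskip
Together with Lemma~\ref{lemma:linearization}, this already gives $\bC_p\le\bA_p$ for even $q$.

\subsection{Near equality}

\begin{lemma}[Rigidity]\label{lemma:rigidity}
Let $T_j$ be causal operators. Suppose that $\norm{h_j}_p\to1$ and $\norm{T_jh_j}_q\to\bA_p$.
Then $(h_j)$ is tight at some heights $\lambda_j$, and
\begin{equation}\label{eq:parallel}
\sup_x\big\|\,|T_j(h_j\one_{(-\infty,x)})\wedge T_jh_j|\,\big\|_{q/2}\longrightarrow0 .
\end{equation}
\end{lemma}

\begin{proof}
Hypotheses and conclusions are unaffected by perturbations of $h_j$ that tend to zero in $L^p$.
So we may assume that each $h_j$ is as in the preceding proof, whose notation we keep.
By \eqref{eq:refined},
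\begin{equation}\label{eq:twolimits}
\int R_j\,d\mu\to1,\qquad\expect\norm{c_{j,\tau}-\expect c_{j,\tau}}_2^2\to0 .
\end{equation}

The first relation shows that $R_j\to1$ in probability for $\mu$, hence also for the equivalent measure
$\prod_i\gamma(y_i)\,dy_i$. It follows that $\Psi_j'(y_1)/\Psi_j'(y_2)\to1$ in probability.
If $k_j$ is a median of $\Psi'_j$ with respect to $\gamma\,dy$, then by independence
$\Psi_j'/k_j\to1$ in probability. The map $\Psi_j$ carries $\gamma\,dy$ to $|h_j|^p\,dx$,
and $|h_j(\Psi_j)|^p=\gamma/\Psi_j'$. So $(h_j)$ is tight at heights $k_j^{-1/p}$.

For $\chi\in L^p(\gamma\,dy)$ put $U_j(\chi)=T_j(h_j\cdot\chi\circ\Psi_j^{-1})$.
This amounts to inserting the factor $\chi(y)$ in the integral \eqref{eq:w}.
By Lemma~\ref{lemma:bessel}, $\norm{U_j(\chi)}_q\le\norm\chi_{L^p(\gamma)}$. Hence the seminorms
\[
N_j(\chi)=\big\|\,|U_j(\chi)\wedge U_j(1)|\,\big\|_n
\]
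are at most $\norm\chi_{L^p(\gamma)}$.

Fix $t\in\reals$ and abbreviate $Y_t=U_j(e^{2\pi ity})$. Set
\[
\beta=\expect\,e^{2\pi it(\tau_1-\tau_2)}>0,\qquad E=Y_t\otimes Y_{-t}-\beta\,Y_0\otimes Y_0 .
\]
Since $y_1-y_2=\tau_1-\tau_2$,
\[
E\otimes Y_0^{\otimes(n-2)}
=p^{(n-1)/2}\,\expect\big[e^{2\pi it(\tau_1-\tau_2)}(c_{j,\tau}-\expect c_{j,\tau})\big],
\]
and this tends to zero in $L^2$ by \eqref{eq:twolimits}.
Projecting the first tensor factor of $E$ onto the orthogonal complement of $Y_t$ gives
$\beta|Y_t\wedge Y_0||Y_0|\le|Y_t||E|$. Therefore
\[
|Y_t\wedge Y_0|^n\le|Y_t\wedge Y_0|\,|Y_t|^{n-1}|Y_0|^{n-1}\le\beta^{-1}|Y_t|^n\,|E||Y_0|^{n-2}.
\]
By the Cauchy--Schwarz inequality, $N_j(e^{2\pi ity})\to0$.

Exponentials span a dense subspace of $L^p(\gamma)$. So $N_j\to0$ pointwise on $L^p(\gamma)$,
and uniformly on compact subsets. The functions $\one_{(-\infty,y)}$, $y\in[-\infty,\infty]$,
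form a compact subset, and \eqref{eq:parallel} follows.
\end{proof}

\section{Comparison with the linear transform}

Let $\nu=\tfrac32$ if $p\le\tfrac75$, and $\nu=(p+2)/2$ otherwise, so that $p<\nu<2$.
The $\nu$-variation of a function $F$ on $\reals$ is
\[
[F]=\sup_{x_0<\dots<x_N}\Big(\sum_i|F(x_i)-F(x_{i-1})|^\nu\Big)^{1/\nu}.
\]
For $g\in L^1$ let $Vg(\xi)$ be the $\nu$-variation of $x\mapsto\int_{-\infty}^xg(t)e^{-2\pi it\xi}\,dt$.
It is a seminorm in $g$, and $|\widehat g|\le Vg\le\norm g_1$. Following \cite{KOR}, define
\[
Qg(\xi)=4\Re\int_{x_1<x_2<x_3<x_4}g(x_1)g(x_2)\overline{g(x_3)g(x_4)}\,
e^{-2\pi i(x_1+x_2-x_3-x_4)\xi}\,dx .
\]
The next lemma collects standard estimates. Its proof is given in \S\ref{section:aux}.

\begin{lemma}[Quartic expansion]\label{lemma:expansion}
There are $c_0,C>0$, depending only on $p$ and absolute for $p\le\tfrac75$, such that for $f,g\in L^1\cap L^p$,
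\begin{gather}
\norm{Vf}_q\le C\norm f_p,\label{eq:V}\\
|Qf-Qg|\le C(Vf+Vg)^3\,V(f-g),\label{eq:Qlip}\\
\big|(\cN f)^2-|\widehat f|^2+Qf\big|\le C(Vf)^6\quad\text{wherever } Vf\le c_0 .\label{eq:taylor}
\end{gather}
\end{lemma}

In the notation \eqref{eq:normalize}, it follows that wherever $\kappa V\phi\le c_0$,
\begin{equation}\label{eq:W}
|W-Q\phi|\le C\kappa^2(V\phi)^6,\qquad|W|\le C(V\phi)^4,\qquad u\le CV\phi .
\end{equation}
By convexity of $t\mapsto t^{q/2}$, one has at every frequency
\begin{equation}\label{eq:convex}
u^q\le|\widehat\phi|^q-\tfrac q2\kappa^2u^{q-2}W .
\end{equation}

\begin{lemma}[Crude comparison]\label{lemma:crude}
One has $\norm u_q^q\le\norm{\widehat\phi}_q^q+C\sigma_p(f)^2$. Here $C$ depends only on $p$,
and is bounded on compact subsets of $(1,\tfrac75]$.
\end{lemma}

\begin{proof}
Let $\sigma=\sigma_p(f)$. Since $\norm u_q\le1$, we may assume that $4\sigma\le c_0$.
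Write $\phi=g+h$ with $\kappa\norm g_1\le2\sigma$ and $\norm h_p\le2\sigma$.
Where $\kappa Vh\le2\sigma$ we have $\kappa V\phi\le4\sigma$, so \eqref{eq:W} and \eqref{eq:convex} give
$u^q\le|\widehat\phi|^q+C\sigma^2(V\phi)^q$. Elsewhere $u\le Vh+|T_f\bar h|$ by \eqref{eq:split},
and the $q$-th power of this function has integral at most $C\sigma^q$. Now integrate, using \eqref{eq:V}.
\end{proof}

\begin{lemma}[Sign near Gaussians]\label{lemma:sign}
Let $p_j\to p$, where either $p<\tfrac75$ or $p_j=p$ for all $j$. Let $f_j=\kappa_j\phi_j$,
with $\kappa_j\to0$ and $\norm{\phi_j-G}_{p_j}\to0$. Let $\Omega_j\subset\reals$ be sets on which
the functions $V\phi_j$ are uniformly bounded, and suppose that $|\reals\setminus\Omega_j|\to0$. Then
\[
\int_{\Omega_j}u_j^{q_j-2}W_j\longrightarrow\int\widehat G^{\,q-2}\,QG>0 .
\]
\end{lemma}

\begin{proof}
Put $Z_j=V(\phi_j-G)$, so that $\int Z_j^{q_j}\to0$. It suffices to prove convergence along subsequences
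for which $Z_j\to0$ and $\one_{\Omega_j}\to1$ almost everywhere.
By \eqref{eq:Qlip} and \eqref{eq:W}, the integrands then converge almost everywhere to $\widehat G^{\,q-2}QG$.
Both $VG$ and $Z_j$ are uniformly bounded on $\Omega_j$. So on that set, for large $j$,
\[
|u_j^{q_j-2}W_j|\le C(V\phi_j)^{q_j+2}\le C(VG)^q+CZ_j^{q_j}.
\]
These majorants converge in $L^1$, which justifies passage to the limit. The limit equals
\[
4\int_{x_1<x_2<x_3<x_4}G(x_1)G(x_2)G(x_3)G(x_4)\,\Gamma(x_1+x_2-x_3-x_4)\,dx,
\]
where $\Gamma$, the Fourier transform of $\widehat G^{\,q-2}$, is a positive Gaussian.
\end{proof}

The next two lemmas deal with the part of $\phi$ that is small in $L^p$ but may be large in $L^1$.

\begin{lemma}[Removal of tails]\label{lemma:tails}
Let $p\le\tfrac75$, $\norm\phi_p=1$ and $0<\eta_0\le1$.
There is $\eta\in\{0\}\cup\{2^{-i}\eta_0:i\ge0\}$ such that
\[
\phi^\flat=\phi\one_{|\phi|\le\eta},\qquad\phi^\sharp=\phi-\phi^\flat,\qquad m=\norm{\phi^\flat}_p^p
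\]
satisfy
\[
m\ge\eta^{1/2},\qquad\norm{\phi^\flat}_2\le\eta_0^{1/20}m,\qquad
\norm{\phi^\sharp}_1\le\int_{|\phi|>\eta_0}|\phi|+30\,\eta_0^{1/10}.
\]
\end{lemma}

\begin{proof}
Let $\eta$ be the first of the numbers $\eta_i=2^{-i}\eta_0$ for which
$\int_{|\phi|\le\eta_i}|\phi|^p\ge\eta_i^{1/2}$, and let $\eta=0$ if there is none. Then
$\norm{\phi^\flat}_2^2\le\eta^{2-p}m\le\eta^{3/2-p}m^2\le\eta_0^{1/10}m^2$.
For each $i$ with $\eta_i>\eta$,
\[
\int_{\eta_{i+1}<|\phi|\le\eta_i}|\phi|\le\eta_{i+1}^{1-p}\eta_i^{1/2}\le2\eta_i^{1/10}.
\]
Sum over $i$.
\end{proof}

\begin{lemma}[Tails do not help]\label{lemma:master}
There is an absolute constant $C_1$ with the following property.
In the situation of Lemma~\ref{lemma:tails}, let $0<\eps\le1\le L$, suppose that $\norm{\phi^\sharp}_1\le L$,
and let $\Omega=\{V\phi^\flat\le\eps\}$. Then
\begin{equation}\label{eq:offOmega}
\int_{\reals\setminus\Omega}u^q\le(C_1L/\eps)^qm^{q-1},\qquad\sigma_p(f)^2\le2L^2\kappa^2+2m .
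\end{equation}
If moreover
\begin{equation}\label{eq:smallness}
(C_1L/\eps)^qm^{q-2}+q(L+\eps)^{q/2}\eta_0^{1/20}\le\tfrac12\bA_p^q,
\end{equation}
then
\begin{equation}\label{eq:master}
\norm u_q^q\le\bA_p^q\big(1-\tfrac12m\big)-\tfrac q2\kappa^2\int_\Omega u^{q-2}W .
\end{equation}
\end{lemma}

\begin{proof}
Off $\Omega$, \eqref{eq:split} gives $u\le(L/\eps)V\phi^\flat+|T_f\overline{\phi^\flat}|$.
With \eqref{eq:V} this yields the first bound in \eqref{eq:offOmega}.
The second holds because $\sigma_p(f)\le\kappa L+m^{1/p}$.

On $\Omega$ we have $|\widehat\phi|\le V\phi\le L+\eps$, so
$\int_\Omega|\widehat\phi|^{2q-2}\le(L+\eps)^q$. Also
$|\widehat\phi|^q\le|\widehat{\phi^\sharp}|^q+q|\widehat\phi|^{q-1}|\widehat{\phi^\flat}|$.
Beckner's inequality for $\phi^\sharp$ and Plancherel's theorem for $\phi^\flat$ now give
\[
\int_\Omega|\widehat\phi|^q\le\bA_p^q(1-m)^{q-1}+q(L+\eps)^{q/2}\eta_0^{1/20}m .
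\]
Integrate \eqref{eq:convex} over $\Omega$, add the first bound in \eqref{eq:offOmega}, and use
\eqref{eq:smallness} together with $(1-m)^{q-1}\le1-m$.
\end{proof}

\section{Large exponents}

\begin{proposition}\label{prop:large}
For all sufficiently large $q$ and all nonzero $f\in L^1\cap L^p$,
\[
\norm u_q^q\le\bA_p^q\big(1-\tfrac14\sigma_p(f)^2\big).
\]
\end{proposition}

\begin{proof}
In this proof $C$ denotes absolute constants. We choose a small absolute constant $\eps\le\frac1{40}$,
then $\delta\le\eps^2/4$ small in terms of $\eps$, and finally take $q$ large in terms of both.
A quantity is called negligible if it is $O(\vartheta^q)$, where $\vartheta<1$ and the implied constant
depend only on $\eps,\delta$.
Since $\bA_p^q\ge\sqrt2\,q^{-1/2}$ and $\sigma_p(f)\le1$, we may assume that
\begin{equation}\label{eq:lower}
\norm u_q^q\ge q^{-1/2}.
\end{equation}

\smallskip\noindent\emph{Step 1. Choice of scale.}
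Let $\theta=\sup_{\lambda>0}\lambda^{p-1}\int_{|\phi|>\lambda}|\phi|\in(0,1]$.
We follow the proof of the Marcinkiewicz interpolation theorem.
For $t>0$ define $\lambda(t)$ by $\theta\lambda(t)^{1-p}=t/p$.
Splitting $\phi$ at height $\lambda(t)$ in \eqref{eq:split} gives
\[
|\{u>t\}|\le q^2t^{-2}\int_{|\phi|\le\lambda(t)}|\phi|^2 .
\]
Since $(p-1)(q-2)=2-p$, it follows that
\[
\norm u_q^q\le q^3\int_{\phi\ne0}|\phi|^2\int_0^{p\theta|\phi|^{1-p}}t^{q-3}\,dt\,dx
=\frac{q^3}{q-2}(p\theta)^{q-2}\le\frac{e\,q^3}{q-2}\,\theta^{q-2}.
\]
By \eqref{eq:lower}, $\theta>1-\delta$. After a dilation of $f$ we may therefore assume that
$\int_{|\phi|>1}|\phi|\ge1-\delta$. Equivalently,
\begin{equation}\label{eq:scale}
\int_{|\phi|\le1}|\phi|^p+\int_{|\phi|>1}|\phi|^p\big(1-|\phi|^{1-p}\big)\le\delta .
\end{equation}

\smallskip\noindent\emph{Step 2. Small values of $u$.}
Let $H=e^{\sqrt\delta(q-1)}$, $h=\phi\one_{|\phi|>H}$ and $g=\phi-h$.
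By \eqref{eq:scale}, $\norm h_p^p\le\delta/(1-e^{-\sqrt\delta})\le2\sqrt\delta$. Also $\norm g_2^2\le H$.
At each frequency, either $u\le2|T_f\bar h|$ or $u\le2|T_f\bar g|$. Hence
\begin{equation}\label{eq:smallvalues}
\int_{u\le1-\eps}u^q\le2^q(2\sqrt\delta)^{q-1}+4(1-\eps)^{q-2}H,
\end{equation}
which is negligible.

\smallskip\noindent\emph{Step 3. The factor $\kappa$ is small.}
Let $d=\log(|a|+|b|)$ at $x=+\infty$. This is the logarithm of the operator norm of the matrix
\eqref{eq:matrix}, and $\cN f=\Lambda(d)$ with $\Lambda(d)=(2\log\cosh d)^{1/2}$.
Cut $f$ at a point into a left part $f_-$ and a right part $f_+$ with equal $L^p$ norms.
The matrix of $f$ is the product of those of $f_+$ and $f_-$, so $d\le d_-+d_+$.

The ratio $\Lambda(d)/\Lambda(d/2)$ is less than $2$ for $d>0$, because $\cosh d<\cosh^4(d/2)$,
and it tends to $\sqrt2$ as $d\to\infty$. So there is $\vartheta=\vartheta(\delta)<1$ such that
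$\cN f\le2\vartheta\max(\cN f_-,\cN f_+)$ wherever $\cN f\ge\delta$.
Since $\norm{\cN f_\pm}_q^q\le\norm{f_\pm}_p^q=2^{1-q}\kappa^q$, we get
\[
\int_{\kappa u\ge\delta}u^q\le4\vartheta^q .
\]
In view of \eqref{eq:lower} and \eqref{eq:smallvalues}, there is a frequency at which
$u>1-\eps$ and $\kappa u<\delta$. Thus $\kappa\le2\delta$.

\smallskip\noindent\emph{Step 4. Tails.}
Apply Lemma~\ref{lemma:tails} with $\eta_0=e^{1-q}$, so that $\eta_0^{1-p}=e$.
By \eqref{eq:scale}, $m\le\delta$ and
\[
\norm{\phi^\sharp}_1\le1+e\delta+30\,\eta_0^{1/10}\le1+\eps .
\]
Apply Lemma~\ref{lemma:master} with $L=1+\eps$. The left side of \eqref{eq:smallness} is at most
\[
(2C_1/\eps)^q\delta^{q-2}+q\,e^{\eps q-(q-1)/20},
\]
which is negligible. So \eqref{eq:master} holds, and $\int_{\reals\setminus\Omega}u^q$ is negligible.

\smallskip\noindent\emph{Step 5. The sign of $W$.}
On $\Omega$ we have $V\phi\le1+2\eps$. By Step 3, \eqref{eq:W} applies there, and
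$\big||\widehat\phi|-u\big|\le\kappa|W|^{1/2}\le C\delta\le\eps$.
Let $\Omega_1=\Omega\cap\{u>1-\eps\}$ and fix $\xi\in\Omega_1$. Then
$u(\xi)\le1+3\eps$ and $|\widehat{\phi^\sharp}(\xi)|\ge1-3\eps$.

Let $\varphi(x)=\omega\phi^\sharp(x)e^{-2\pi ix\xi}$, where the unimodular constant $\omega$ makes $\int\varphi$ positive.
Then $\int(|\varphi|-\Re\varphi)\le4\eps$, and by the Cauchy--Schwarz inequality
\[
\big\|\varphi-|\varphi|\big\|_1^2\le2\norm\varphi_1\int(|\varphi|-\Re\varphi)\le16\eps .
\]
We have $Q\phi^\sharp(\xi)=Q\varphi(0)$, while $Q(|\varphi|)(0)=\frac16\norm\varphi_1^4$.
Two applications of \eqref{eq:Qlip}, followed by \eqref{eq:W}, give
\[
W(\xi)\ge\tfrac16-C\sqrt\eps\ge\tfrac17u(\xi)^2 .
\]

On $\Omega\setminus\Omega_1$ we use only $|W|\le C(V\phi)^2$. By H\"older's inequality, \eqref{eq:V} and
\eqref{eq:smallvalues}, the integral of $u^{q-2}|W|$ over this set is negligible.
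The integral of $u^q$ over $\reals\setminus\Omega_1$ is negligible as well. Hence by \eqref{eq:lower},
\[
\int_\Omega u^{q-2}W\ge\tfrac18q^{-1/2}.
\]
Now \eqref{eq:master} gives
\[
\norm u_q^q\le\bA_p^q\big(1-\tfrac12m\big)-\tfrac1{16}q^{1/2}\kappa^2
\le\bA_p^q\big(1-\tfrac12m-2\kappa^2\big).
\]
Since $\sigma_p(f)^2\le8\kappa^2+2m$, the proof is complete.
\end{proof}

\section{Compactness}

The next lemma expresses the curvature of the surface on which the vectors \eqref{eq:partial} lie.

\begin{lemma}[Curvature]\label{lemma:curvature}
For each $t_0>0$ there is $c>0$ with the following property. If $t=|\iota(\rho)|\ge t_0$ and
$t'=|\iota(\rho')|\in[t/3,2t/3]$, then $|\iota(\rho')\wedge\iota(\rho)|\ge ct^2$.
\end{lemma}

\begin{proof}
We have $|\langle\iota(\rho),\iota(\rho')\rangle|\le-\log(1-|\rho'|)\le t'^2+\log2$. So for $t\ge3$,
\[
\frac{|\langle\iota(\rho),\iota(\rho')\rangle|}{tt'}\le\frac23+\frac{3\log2}{t^2}\le\frac9{10},
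\]
which suffices. The pairs $(\rho,\rho')$ with $t_0\le t\le3$ form a compact set, on which $\rho,\rho'$ are nonzero and
distinct. The first two coordinates show that $\iota(\rho)$ and $\iota(\rho')$ are then linearly independent.
\end{proof}

\begin{proposition}[Near-extremizers are nearly small Gaussians]\label{prop:compact}
Let $q\ge4$ be an even integer and let $q_j\to q$. Let $f_j=\kappa_j\phi_j$, normalized as in
\eqref{eq:normalize} with exponent $p_j$, and suppose that $\liminf_j\norm{u_j}_{q_j}\ge\bA_p$.
Then, after a symmetry is applied to each $f_j$,
\[
\kappa_j\to0\qquad\text{and}\qquad\norm{\phi_j-G}_{p_j}\to0 .
\]
\end{proposition}

\begin{proof}
Let $T_j=T_{f_j}$. Write $1/q_j=(1-\theta_j)/q+\theta_j\alpha_j$, with $\alpha_j\in\{0,\frac12\}$ and
$0\le\theta_j\to0$.

\smallskip\noindent\emph{Step 1. Tightness.}
Choose a set $E_j$ on which $|\phi_j|$ is bounded above and below, with
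$\norm{\phi_j\one_{\reals\setminus E_j}}_{p_j}\le1/j$. Consider the analytic family
\[
h_{j,z}=\one_{E_j}\,\overline{\phi_j}\,|\phi_j|^{p_j(1-z)-1}.
\]
The three lines argument of Riesz and Thorin, with Lemma~\ref{lemma:bessel} used on the line $\Re z=\alpha_j$, gives
\[
\norm{T_jh_{j,1/q_j}}_{q_j}\le\sup_{\Re z=1/q}\norm{T_jh_{j,z}}_q^{1-\theta_j}.
\]
So there are functions $h_j$ with $|h_j|^p=|\phi_j|^{p_j}\one_{E_j}$ and $\liminf_j\norm{T_jh_j}_q\ge\bA_p$.
By Theorem~\ref{thm:causal} and Lemma~\ref{lemma:rigidity}, $(h_j)$ is tight at some heights, and hence so is $(\phi_j)$.
After dilating $f_j$, and redefining $T_j$ accordingly, we may assume that $(\phi_j)$ is tight at height $1$.

\smallskip\noindent\emph{Step 2. Passage to the exponent $q$.}
Let $\phi_j^K=\phi_j\one_{|\log|\phi_j||\le K}$. Its $L^1$ and $L^2$ norms are at most $e^K$.
Choose $K_j\to\infty$ with $K_j\theta_j\to0$, and let $g_j=\phi_j^{K_j}$. Then
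$\norm{\phi_j-g_j}_{p_j}\to0$. Also $|g_j|^p=(1+o(1))|g_j|^{p_j}$ uniformly, so $\norm{g_j}_p\to1$.
H\"older's inequality gives
\begin{equation}\label{eq:passage}
\norm{T_j\bar g_j}_{q_j}\le\norm{T_j\bar g_j}_q^{1-\theta_j}e^{K_j\theta_j}.
\end{equation}
Thus $\norm{T_j\bar g_j}_q\to\bA_p$, and \eqref{eq:parallel} holds for $\bar g_j$.

Put $Y_j(x)=T_j(\bar\phi_j\one_{(-\infty,x)})$, so that $|Y_j(\infty)|=u_j$.
Replacing $g_j$ by $\phi_j$ changes the wedge product in \eqref{eq:parallel} by a function whose $L^{q_j/2}$ norm
tends to zero. Hence for every sequence $x_j$,
\begin{equation}\label{eq:inmeasure}
|Y_j(x_j)\wedge Y_j(\infty)|\to0\quad\text{in Lebesgue measure.}
\end{equation}

\smallskip\noindent\emph{Step 3. Proof that $\kappa_j\to0$.}
We first find $\eps>0$ such that $|\{u_j>\eps\}|\ge\eps$ for large $j$.
Fix $K$ so that $\norm{\phi_j-\phi_j^K}_{p_j}\le\bA_p/8$ for large $j$, and let $w_j=|T_j\overline{\phi_j^K}|$.
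Then $\norm{w_j-u_j}_{q_j}\le\bA_p/8$ and $\norm{w_j}_{q_j}\ge\bA_p/2$.
On the set where $u_j\le w_j/2$ we have $w_j\le2|w_j-u_j|$, so the norm of $w_j$ on that set is at most $\bA_p/4$.
The $L^2$ and $L^\infty$ norms of $w_j$ are at most $e^K$. Therefore
\[
(\bA_p/4)^{q_j}\le\int_{u_j>w_j/2}w_j^{q_j}\le(2\eps)^{q_j-2}e^{2K}+e^{Kq_j}|\{u_j>\eps\}| ,
\]
and any sufficiently small $\eps$ will do.

Let the points $-\infty=x_{j,0}<\dots<x_{j,N}=\infty$ divide $|\phi_j|^{p_j}dx$ into $N$ equal parts. Then
\[
\sum_{i=1}^N\norm{Y_j(x_{j,i})-Y_j(x_{j,i-1})}_{q_j}^{q_j}\le N^{2-q_j}.
\]
Fix $N$ large in terms of $\eps$. By Chebyshev's inequality, for large $j$ there is a set of measure at least $\eps/2$
on which $u_j>\eps$ and all $N$ increments have length at most $\eps/3$.
At each point of this set, $|Y_j(x_{j,i})|\in[u_j/3,2u_j/3]$ for some $i$.

Suppose that $\kappa_j\ge\kappa_0>0$ along a subsequence. By \eqref{eq:partial}, the vectors $\kappa_jY_j(x)$ lie
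in the range of $\iota$. Lemma~\ref{lemma:curvature}, with $t_0=\kappa_0\eps$, shows that
\[
\max_{i}|Y_j(x_{j,i})\wedge Y_j(\infty)|\ge c\eps^2
\]
on a set of measure at least $\eps/2$. This contradicts \eqref{eq:inmeasure}.

\smallskip\noindent\emph{Step 4. Convergence to a Gaussian.}
For every $K$ we have $\sigma_{p_j}(f_j)\le\kappa_je^K+\norm{\phi_j-\phi_j^K}_{p_j}$. So $\sigma_{p_j}(f_j)\to0$,
and Lemma~\ref{lemma:crude} gives $\liminf_j\norm{\widehat{\phi_j}}_{q_j}\ge\bA_p$.
As in \eqref{eq:passage}, it follows that $\norm{\widehat{g_j}}_q\to\bA_p$.
By \eqref{eq:christ} there are Gaussians $G_j$ of unit $L^p$ norm with $\norm{g_j-G_j}_p\to0$.

The sequence $(G_j)$ is tight at height $1$, so $\norm{G_j}_\infty$ is bounded above and below.
After further symmetries, whose dilation factors are bounded above and below,
we have $g_j\to G$ in $L^p$. These symmetries preserve the relations $\kappa_j\to0$ and
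$|g_j|^{p_j}\le C|g_j|^p$. Thus $|g_j-G|^{p_j}\le C(|g_j|^p+G)$.
These majorants converge in $L^1$, so $\norm{g_j-G}_{p_j}\to0$, and hence $\norm{\phi_j-G}_{p_j}\to0$.
\end{proof}

\section{Exponents near even integers}

\begin{proposition}\label{prop:neareven}
For each even integer greater than $2$ there are a neighborhood of it and a constant $c>0$ such that
\[
\norm u_q^q\le\bA_p^q\big(1-c\,\sigma_p(f)^2\big)
\]
for all $q$ in that neighborhood and all nonzero $f\in L^1\cap L^p$.
\end{proposition}

\begin{proof}
Otherwise there are an even integer $q\ge4$, exponents $q_j\to q$, and functions $f_j$ with
\begin{equation}\label{eq:contrary}
\norm{u_j}_{q_j}^{q_j}>\bA_{p_j}^{q_j}\big(1-j^{-1}\sigma_{p_j}(f_j)^2\big).
\end{equation}
By Proposition~\ref{prop:compact} we may assume that $\kappa_j\to0$ and $\norm{\phi_j-G}_{p_j}\to0$.
Since $p\le\frac43$, we may also assume that $p_j\le\frac75$. For each fixed $\eta>0$ we then have
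\begin{gather}
\limsup_j\int_{|\phi_j|>\eta}|\phi_j|\le\norm G_1<\tfrac32,\label{eq:Gtail1}\\
\limsup_j\int_{|\phi_j|\le\eta}|\phi_j|^{p_j}\le\int_{G\le2\eta}G^p\le C_2\eta,
\qquad C_2=2\int G^{p-1}.\label{eq:Gtail2}
\end{gather}
Indeed, the sets $\{|\phi_j|>\eta\}$ have bounded measure, and $|\phi_j|\le|\phi_j-G|$ wherever
$|\phi_j|\le\eta$ and $G>2\eta$.

Fix $\eta_0>0$ so small that
\[
30\,\eta_0^{1/10}\le\tfrac12,\qquad C_2\eta_0^{1/2}<1,\qquad q\,3^{q/2}\eta_0^{1/20}\le\tfrac14\bA_p^q .
\]
Apply Lemma~\ref{lemma:tails} to $\phi_j$, obtaining a level $\eta^{(j)}$ and a mass $m_j\ge(\eta^{(j)})^{1/2}$.
By \eqref{eq:Gtail2}, each value $2^{-i}\eta_0$ occurs as $\eta^{(j)}$ only finitely often.
So $\eta^{(j)}\to0$, and by \eqref{eq:Gtail2} again, $m_j\to0$.
By \eqref{eq:Gtail1}, $\norm{\phi_j^\sharp}_1\le2$ for large $j$.

Thus Lemma~\ref{lemma:master} applies with $L=2$ and $\eps=1$, and \eqref{eq:smallness} holds for large $j$.
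On the resulting sets $\Omega_j$ we have $V\phi_j\le3$, and $|\reals\setminus\Omega_j|\to0$ by \eqref{eq:V}.
By \eqref{eq:master} and Lemma~\ref{lemma:sign}, there is $c>0$ such that for large $j$,
\[
\norm{u_j}_{q_j}^{q_j}\le\bA_{p_j}^{q_j}\big(1-\tfrac12m_j\big)-c\kappa_j^2 .
\]
Since $0<\sigma_{p_j}(f_j)^2\le8\kappa_j^2+2m_j$, this contradicts \eqref{eq:contrary}.
\end{proof}

\section{Proof of the quartic expansion}\label{section:aux}

\begin{proof}[Proof of Lemma~\ref{lemma:expansion}]
Inequality \eqref{eq:V} is the variational Menshov--Paley--Zygmund theorem; see \cite{OSTTW}.
We recall the argument, which uses the partitions of \cite{CK1}, in order to exhibit the constant.
Let $D_l$, $l\ge0$, be nested partitions of $\reals$ into $2^l$ intervals of equal mass for $|f|^p\,dx$.
Up to a set of mass zero, any interval is the disjoint union of the maximal members of $\bigcup_lD_l$ that it contains.
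At most two of these belong to each $D_l$, and disjoint intervals use distinct members. So
\[
Vf\le2\sum_{l\ge0}\Big(\sum_{I\in D_l}|\widehat{f\one_I}|^\nu\Big)^{1/\nu}.
\]
Since $\nu\le q$, the inequalities of Minkowski and Hausdorff--Young give
$\norm{Vf}_q\le2\sum_l2^{l(1/\nu-1/p)}\norm f_p$. The sum is finite, and is bounded uniformly for $p\le\frac75$.

Let $F,H$ be primitives of integrable functions, vanishing at $-\infty$. Then
$\norm H_\infty\le[H]$ and $[FH]\le2[F][H]$. Since $\nu<2$, the inequality of L.~C.~Young \cite{young} gives
\begin{equation}\label{eq:young}
\Big[\int_{-\infty}^{\,\cdot}H\,dF\Big]\le C_\nu[H][F].
\end{equation}
Fix $\xi$ and let $F(x)=\int_{-\infty}^xf(t)e^{-2\pi it\xi}\,dt$, so that $[F]=Vf(\xi)$.
Performing the integrations in $x_1,x_2,x_4$ in the definition of $Q$, we find
\begin{equation}\label{eq:Qformula}
Qf=2\Re\int F^2\,\big(\overline{\widehat f}-\bar F\big)\,d\bar F
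=2\Re\Big(\overline{\widehat f}\int F^2\,d\bar F\Big)-\tfrac12|\widehat f|^4 .
\end{equation}
Now \eqref{eq:Qlip} follows from \eqref{eq:young} by multilinearity.

The function $r=b/a$ satisfies the Riccati equation $r=F-\int_{-\infty}^{\,\cdot}r^2\,d\bar F$.
Let $y(x)$ be the $\nu$-variation of $r$ on $(-\infty,x]$. It is continuous, vanishes at $-\infty$, and satisfies
$y\le[F]+Cy^2[F]$. If $[F]\le c_0$ and $c_0$ is small, continuity forces $[r]\le2[F]$.
Hence $[r-F]\le C[F]^3$, and one more substitution gives
\[
r(\infty)=\widehat f-\int F^2\,d\bar F+O([F]^5).
\]
Finally $(\cN f)^2=-\log(1-|r(\infty)|^2)=|r(\infty)|^2+\frac12|r(\infty)|^4+O([F]^6)$.
Comparison with \eqref{eq:Qformula} gives \eqref{eq:taylor}.
\end{proof}

\section{Conclusion of the proofs}

Let $\cE$ be the union of an open half-line on which Proposition~\ref{prop:large} holds
with open neighborhoods, in $(2,\infty)$, of the even integers $q\ge4$ on which Proposition~\ref{prop:neareven} holds.
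Write $\delta=\dist_p(\phi,\frakG)\le1$ and $\sigma=\sigma_p(f)$.
By \eqref{eq:christ} and Lemma~\ref{lemma:crude}, for each $p\in(1,2)$,
\begin{equation}\label{eq:both}
\norm{\widehat\phi}_q^q\le\bA_p^q-c\delta^2,\qquad\norm u_q^q\le\bA_p^q-c\delta^2+C\sigma^2 .
\end{equation}
By concavity of the $q$-th root, \eqref{eq:sharpened} follows from any bound of the form
\begin{equation}\label{eq:goal}
\norm u_q^q\le\bA_p^q-c(\delta^2+\sigma^2).
\end{equation}

\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:sharpened}]
For $q\in\cE$ we know that $\norm u_q^q\le\bA_p^q-c\sigma^2$.
Take a convex combination of this with the second inequality in \eqref{eq:both}, giving small weight to the latter.
The result is \eqref{eq:goal}, which proves Theorem~\ref{thm:sharpened}.
Theorem~\ref{thm:main} follows, because $\sigma>0$ and $\bC_p\ge\bA_p$; the last fact is recalled in \S\ref{section:sharpness}.
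\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
Fix $p$. If the theorem fails, there are $f_j\in L^1\cap L^p$ with $\sigma_j\to0$ and
\begin{equation}\label{eq:contrary2}
\norm{u_j}_q^q>\bA_p^q-j^{-1}(\delta_j^2+\sigma_j^2).
\end{equation}
By \eqref{eq:both}, $\delta_j\to0$. After applying symmetries we may write $\phi_j=t_jG+\psi_j$,
with $t_j\to1$ and $\norm{\psi_j}_p\le2\delta_j$. (If $\delta_j=0$ then $\phi_j$ is a Gaussian, by \cite{lieb}.)
The definition of the amplitude gives
\begin{equation}\label{eq:kappasigma}
\kappa_j\int_0^1|\phi_j|\le\sigma_j(1+\kappa_j),
\end{equation}
so $\kappa_j\to0$. It also gives $\sigma_j\le2\kappa_j+2\delta_j$ for large $j$.

Let $\Omega_j=\{V\psi_j\le1\}$. Off $\Omega_j$ we have $u_j\le2V\psi_j+|T_{f_j}\bar\psi_j|$ by \eqref{eq:split},
so the integral of $u_j^q$ there is at most $C\delta_j^q$.
On $\Omega_j$ we use \eqref{eq:convex} and Lemma~\ref{lemma:sign}. With \eqref{eq:both}, this gives for large $j$
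\[
\norm{u_j}_q^q\le\bA_p^q-c\delta_j^2+C\delta_j^q-c\kappa_j^2 .
\]
Since $q>2$, this contradicts \eqref{eq:contrary2}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:allp}]
In terms of $\alpha=1/q$, the quantity $B(\alpha)=\log\bA_p$ satisfies
\[
B(\alpha)=\tfrac12\big(\alpha\log\alpha-(1-\alpha)\log(1-\alpha)\big),\qquad
B''(\alpha)=\frac{1-2\alpha}{2\alpha(1-\alpha)} .
\]
Apply the Riesz--Thorin theorem to $T_f$, using Theorem~\ref{thm:causal} and Lemma~\ref{lemma:bessel}.
On each interval $[\frac1{2n+2},\frac1{2n}]$, $n\ge1$, it shows that $\log\bC_p$ lies below the chord of $B$.
In particular $\bC_p<1$ for $p\in(1,2)$.

For $n\ge2$ we have $B''\le n+1$ on this interval, so the chord exceeds $B$ by at most
$(32n^2(n+1))^{-1}\le\frac1{384}$. For $n=1$ put $t=\frac12-\alpha\in[0,\frac14]$.
Then $B''\le\frac{16}3t$, so the excess is at most
$\frac89t(\frac1{16}-t^2)\le(108\sqrt3)^{-1}$. Both bounds are less than $\log1.006$.
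\end{proof}

\section{Sharpness}\label{section:sharpness}

Fix $\phi\in L^1\cap L^p$ with $\norm\phi_p=1$, and let $f=\kappa\phi$ with $\kappa\to0$.
Since $V\phi\le\norm\phi_1$, the estimates \eqref{eq:W} hold at every frequency. With \eqref{eq:V} they give
\[
\norm u_q^q=\norm{\widehat\phi}_q^q+O(\kappa^2).
\]
Taking $\phi=G$ shows that $\bC_p\ge\bA_p$. For this choice $\bA_p-\norm u_q=O(\kappa^2)$, while
$\sigma_p(\kappa G)\ge c\kappa$ as in \eqref{eq:kappasigma}. So the power of $\sigma_p(f)$ in
\eqref{eq:sharpened} cannot be lowered.

For general $\phi$, the limit of \eqref{eq:sharpened} as $\kappa\to0$ is \eqref{eq:christ}.
The power of the distance is optimal there \cite{christ}, and hence is optimal in \eqref{eq:sharpened}.

\section{A remark}

We have not computed $q_0$, and the neighborhoods of the even integers come from a compactness argument.
By Theorem~\ref{thm:small}, a counterexample to the conjecture at one of the remaining exponents
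would have amplitude bounded below in terms of $p$.
By Corollary~\ref{cor:allp}, it could exceed $\bA_p$ only slightly.

The full conjecture would follow if Theorem~\ref{thm:causal} held for every real $q>2$.
Our proof uses $q/2$ tensor factors, while the arguments of Beckner and Lieb for general $q$ use
Gaussian structure of the Fourier kernel that causal kernels lack.
We do not know whether Theorem~\ref{thm:causal} extends to these exponents.

\begin{thebibliography}{20}

\bibitem{babenko}
K.~I.~Babenko, {\em An inequality in the theory of Fourier integrals},
Izv. Akad. Nauk SSSR Ser. Mat. 25 (1961), 531--542.

\bibitem{barthe}
F.~Barthe, {\em Optimal Young's inequality and its converse: a simple proof},
Geom. Funct. Anal. 8 (1998), 234--242.

\bibitem{beckner}
W.~Beckner, {\em Inequalities in Fourier analysis}, Ann. of Math. (2) 102 (1975), 159--182.

\bibitem{christ}
M.~Christ, {\em A sharpened Hausdorff-Young inequality}, preprint (2014), arXiv:1406.1210.

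\bibitem{CK1}
M.~Christ and A.~Kiselev, {\em Maximal functions associated to filtrations},
J. Funct. Anal. 179 (2001), 409--425.

\bibitem{CK2}
M.~Christ and A.~Kiselev, {\em WKB asymptotic behavior of almost all generalized eigenfunctions for
one-dimensional Schr\"odinger operators with slowly decaying potentials},
J. Funct. Anal. 179 (2001), 426--447.

\bibitem{kovac}
V.~Kova\v{c}, {\em Uniform constants in Hausdorff-Young inequalities for the Cantor group model of the
scattering transform}, Proc. Amer. Math. Soc. 140 (2012), 915--926.

\bibitem{KOR}
V.~Kova\v{c}, D.~Oliveira e Silva, and J.~Rup\v{c}i\'c,
{\em A sharp nonlinear Hausdorff--Young inequality for small potentials},
Proc. Amer. Math. Soc. 147 (2019), 239--253.

\bibitem{lieb}
E.~H.~Lieb, {\em Gaussian kernels have only Gaussian maximizers}, Invent. Math. 102 (1990), 179--208.

\bibitem{MTT}
C.~Muscalu, T.~Tao, and C.~Thiele,
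{\em A Carleson type theorem for a Cantor group model of the scattering transform},
Nonlinearity 16 (2003), 219--246.

\bibitem{OSTTW}
R.~Oberlin, A.~Seeger, T.~Tao, C.~Thiele, and J.~Wright, {\em A variation norm Carleson theorem},
J. Eur. Math. Soc. 14 (2012), 421--464.

\bibitem{suragan}
D.~Suragan, {\em The nonlinear Hausdorff--Young inequality}, preprint (2026), arXiv:2608.15895.

\bibitem{young}
L.~C.~Young, {\em An inequality of the H\"older type, connected with Stieltjes integration},
Acta Math. 67 (1936), 251--282.

\end{thebibliography}
\end{document}
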